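# Universality of β-ensembles at singular points of the spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every β > 0, every confining real analytic potential and every point in the support of its equilibrium measure, we prove that the rescaled β-ensemble converges to a point process that depends only on β and on the order of vanishing of the density. This includes merging cuts and all higher-order edges, for which local limits were known only at β = 2. The convergence holds in total variation on polynomially growing windows, with a polynomial rate. We also obtain double scaling limits and bulk universality for rough potentials. Finally, we show that the operators conjectured by Krishnapur, Rider and Virág do not describe the higher-order edges.

## 1. Introduction

Fix β > 0 and a continuous $V$ with $V(x)/\log|x|\to\infty$ as $|x|\to\infty$. The β-ensemble is the law on $\mathbb R^N$ with density proportional to
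$$\prod_{i<j}|\lambda_i-\lambda_j|^\beta\prod_i e^{-\beta NV(\lambda_i)/2}.$$
Write $U^\nu(z)=\int\log|z-t|\,d\nu(t)$, and identify densities with measures. In all cases below the equilibrium measure has a bounded density $\varrho_V$ with compact support $S$. With a suitable constant, the effective potential
$$\zeta_V=V/2-U^{\varrho_V}-\text{const}$$
is nonnegative and vanishes on $S$.

If $V$ is real analytic, there is a real analytic function $q$ such that [DKM, KM]
$$\varrho_V=\pi^{-1}\sqrt{\max(-q,0)},\qquad (\zeta_V')^2=q\ \text{ off } S.\tag{1.1}$$
The set $S$ is then a finite union of intervals. Up to reflection, each $E\in S$ is of one of two kinds, with $c_E>0$ and an integer $k\ge0$.

* **Interior point**, $\kappa=2k$: here $\varrho_V(E+x)=c_E|x|^\kappa(1+O(x))$.
* **Edge**, $\kappa=2k+\frac12$: the same formula holds for $x<0$, and $\varrho_V(E+x)=0$ for small $x>0$.

The point is *regular* if $k=0$ and *singular* otherwise. Every $\kappa$ occurs for a polynomial $V$: take $\varrho_V$ proportional to $x^{2k}\sqrt{1-x^2}$ or to $(1-x)^{2k}\sqrt{1-x^2}$. The local process at $E$ is
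$$X_N=\sum_i\delta_{A_N(\lambda_i-E)},\qquad A_N=(c_EN)^{1/(\kappa+1)}.$$

### Previous results

For β = 2, Riemann–Hilbert methods treat regular points [DKMVZ], merging cuts [BI, CK] and higher-order edges [CV, CIK]. For β = 1, 4, universality is known at regular points [DG, S1]. Little [L] found a Riemann–Hilbert problem for the β = 4 skew-orthogonal polynomials. He named the non-standard universality classes, in particular merging cuts, as a goal of its asymptotic analysis.

For general β, the regular limits are $\mathrm{Sine}_\beta$ [VV] and $\mathrm{Airy}_\beta$ [RRV]. Their universality was proved in [BEY1, BEY2, KRV, S2, BFG, Be] for sufficiently smooth, non-critical potentials. Recent work characterizes these regular limits by loop equations (for rational β) [BH] and, in the bulk, by DLR equations [As, CL]. For critical potentials there is a macroscopic central limit theorem [BLS].

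At an edge with $k\ge1$, Krishnapur, Rider and Virág [KRV, §13] conjectured that the rescaled tridiagonal model, and in particular its extreme eigenvalue, converges to
$$\mathcal S_{\beta,k}=-\frac{d^2}{dx^2}+x^{\frac1{2k+1}}+\frac2{\sqrt\beta}\,x^{-\frac k{2k+1}}W'(x),$$
where $W'$ is white noise on the half-line. To my knowledge, even the existence of a local limit at a singular point of $S$ was open for every β ≠ 2.

### New results

Let $\mathrm{TV}_R$ denote the total variation distance between the laws of two point processes restricted to $(-R,R)$.

**Theorem A.** For every β > 0 and every $\kappa$ as above there is a simple point process $\Xi_{\beta,\kappa}$ with the following property. For every real analytic $V$ and every $E\in S$ with exponent $\kappa$, there is $c>0$ such that for large $N$
$$\mathrm{TV}_{N^c}(X_N,\Xi_{\beta,\kappa})\le N^{-c}.\tag{1.2}$$
All correlation functions converge in $L^1_{\rm loc}$.

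Nothing is assumed about the number of cuts or about other singular points. The Gaussian case identifies $\Xi_{\beta,0}$ and $\Xi_{\beta,1/2}$ with $\mathrm{Sine}_\beta$ and $\mathrm{Airy}_\beta$, up to scaling.

**Theorem B (double scaling).** Let $V$ be real analytic with $\zeta_V>0$ off $S$, and let $E$ be the only singular point of $S$. Put $\alpha=1/(\kappa+1)$ if $E$ is interior and $\alpha=1/(2\kappa+2)$ if $E$ is an edge. There is $b_V>0$ such that, for each $s\in\mathbb R$, the ensemble with potential $(1-b_VsN^{\alpha-1})V$ satisfies (1.2) with a limit $\Xi_{\beta,\kappa,s}$ that does not depend on $V$.

The case $\kappa=2$ is the transition at which two cuts merge. For β = 2 it is described by Painlevé II.

**Theorem C (rough potentials).** Let $V$ be locally Hölder continuous, with bounded equilibrium density. Suppose that $\varrho_V(E+x)=c_E+O(|x|^{\alpha})$ for some $c_E,\alpha>0$. Then (1.2) holds with $\kappa=0$, so the limit is $\mathrm{Sine}_\beta$.

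**Theorem D (higher-order Tracy–Widom laws).** Let $V$ be real analytic, let $E=\max S$ have exponent $\kappa=2k+\frac12$, and suppose $\zeta_V>0$ on $(E,\infty)$. Then $A_N(\lambda_{\max}-E)$ converges in law to $\xi=\max\Xi_{\beta,\kappa}$, and
$$\mathbb P(\xi>t)\le e^{-ct^{2k+3/2}}\quad\text{for large }t.$$
For $k\ge1$, no positive multiple of $\xi$ has the law of $-\inf\operatorname{spec}\mathcal S_{\beta,k}$. The conjecture of [KRV] therefore fails for every β > 0 and $k\geq 1$.

The limits are constructed as infinite-volume limits of explicit finite gases. We do not obtain Painlevé or operator formulas for them, and we do not treat points outside $S$ where a new cut is born.

### Method and credits

At a singular point there is no solvable model to compare with, and the Hamiltonian is not convex. We use monotonicity, which holds for every potential. The proof has three steps.

1. A maximum principle gives polylogarithmic rigidity, with no off-criticality assumption.
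2. After conditioning on the exterior of a mesoscopic window, we trap the gas between two smooth model gases in the likelihood-ratio order. The models are built from harmonic barriers. This shows that the centre sees the exterior through at most one real number, a phase.
3. Poisson summation removes the phase.

Several ingredients are borrowed. Conditioning on the exterior is from [BEY1], and the change of variables in Lemma 3 follows [S2, BFG]. Viewing a one-particle conditional law as a weighted Lagrange polynomial is due to Ameur in the planar setting [A, AR]. Our use of the maximum principle resembles Blatt's discrepancy theorem [Bl]. The total positivity of the Vandermonde density is classical [KR], as is the logarithmic cutoff of Mermin–Wagner arguments [FP].

## 2. A locality theorem

Let $\rho$ be a real, compactly supported function whose integral is a positive integer $n$. Let $\zeta:\mathbb R\to(-\infty,\infty]$ be Borel. The *gas* $\mathbb P[\rho,\zeta]$ is the law of $X=\sum_{i=1}^n\delta_{x_i}$ under the density proportional to
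$$\prod_{i<j}|x_i-x_j|^\beta\prod_ie^{-\beta(U^\rho+\zeta)(x_i)}.$$
We call the gas $(N,C_0)$-*tame* if the following hold.

* **(T1)** $n\le N^{C_0}$, $\operatorname{supp}\rho\subset[-N^{C_0},N^{C_0}]$, $\|\rho\|_{L^{3/2}}\le N^{C_0}$, and the negative part satisfies $\int\rho_-\le C_0$.
* **(T2)** $\zeta\ge-C_0$, and each point of $\operatorname{supp}\rho$ lies in a closed interval of length $N^{-C_0}$ on which $\zeta\le C_0$.
* **(T3)** $\int_{|x|>N^{C_0}}e^{-\beta\zeta}\le e^{-(\log N)^2}$.

A *profile* is a pair $(\rho,\zeta)$, with $\rho\in L^{3/2}_{\rm loc}(\mathbb R)$ real and $\zeta$ as above, such that for some $x_0,C\ge1$ and $\gamma\in(0,1]$ the following hold.

* **(P1)** $\zeta\ge-C$, and each point of $\operatorname{supp}\rho$ lies in a closed interval of length $1/C$ on which $\zeta\le C$.
* **(P2)** For $x\le-x_0$ we have $\zeta=0$, $\rho\in C^3$, $|x|\rho(x)\ge|x|^\gamma$, and $|\rho^{(j)}(x)|\le C|x|^{-j}\rho(x)$ for $j\le3$.
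* **(P3)** For $x\ge x_0$, either the conditions in (P2) hold (*two-sided case*), or $\rho=0$ and $\zeta(x)\ge x^\gamma$ (*one-sided case*).

These conditions imply that $\rho$ grows at most polynomially. Given a profile, a gas $\mathbb P[\rho_N,\zeta_N]$ is $(N,C_0,\delta)$-*admissible* if it is $(N,C_0)$-tame and, on $[-N^\delta,N^\delta]$,
$$\|\rho_N-\rho\|_{L^{3/2}}\le N^{-\delta},\qquad \zeta-N^{-\delta}\le\zeta_N\le\zeta+N^{-\delta}.$$

**Theorem 1.** For every β > 0 and every profile there is a simple point process $\Xi$ with the following property. For all $C_0\ge1$ and $\delta\in(0,1]$ there is $c>0$ such that, for large $N$, every $(N,C_0,\delta)$-admissible gas $\mathbb P$ satisfies
$$\mathrm{TV}_{N^c}(\mathbb P,\Xi)\le N^{-c}.$$
Along any such sequence of gases, the correlation functions converge in $L^1_{\rm loc}$ to those of $\Xi$.

**Conventions.** Throughout, $N$ is large. Constants $c,C>0$ may change from line to line and depend only on β, the profile, $C_0$ and $\delta$. We write $A\prec B$ for $|A|\le(\log N)^CB$, and $\|\cdot\|$ for total variation distance. Put
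$$\Lambda_0=(\log N)^4,\qquad H=(\log N)^7,\qquad\Lambda=3H.$$
We use the following elementary fact, proved by conditioning on the event in question.

> **(∗)** If $dQ/dP=\text{const}\cdot e^\Theta$, and $|\Theta|\le\varepsilon$ on an event of probability at least $1-\varepsilon$ under both $P$ and $Q$, then $\|P-Q\|\le C\varepsilon$.

## 3. Rigidity

**Lemma 2.** For a tame gas $\mathbb P[\rho,\zeta]$:

(a) the one-point function is at most $N^Ce^{-\beta\zeta(x)}$;

(b) with probability at least $1-e^{-(\log N)^2/2}$, the function $h(x)=(X-\rho)((-\infty,x])$ satisfies $\|h\|_\infty\le\Lambda_0$.

*Proof.* Let $\tilde\rho=n\rho_+/\int\rho_+$. Then $\rho-\tilde\rho$ has integral zero and $L^1$ norm at most $2C_0$. By (T1) and Hölder's inequality, $|U^{\rho-\tilde\rho}|\le C\log N$. Moving this potential into $\zeta$, we may assume $\rho\ge0$. This changes $h$ by $O(1)$, replaces the bounds on $\zeta$ in (T2) by $C\log N$, and costs a factor $N^C$ in (T3).

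Write $U=U^\rho$. Hölder's inequality gives $|U(z)-U(z')|\le CN^{C_0}|z-z'|^{1/3}$. Fix $r_0=N^{-C}\le N^{-C_0}$ so small that $|U(z)-U(z')|\le1$ for $|z-z'|\le r_0$, and that intervals of length $2r_0$ have $\rho$-mass at most 1.

Label the particles exchangeably and put
$$P(z)=\prod_i(z-x_i),\quad P_j(z)=\frac{P(z)}{z-x_j},\quad u=\log|P|-U,\quad u_j=\log|P_j|-U.$$
The functions $u$ and $u_j$ are upper semicontinuous on the Riemann sphere and subharmonic off $\operatorname{supp}\rho$, and $u(\infty)=0$. Their maxima $u^*\ge0$ and $u_j^*$ are therefore attained on $\operatorname{supp}\rho$.

*One-particle estimate.* Let $u_j(x_*)=u_j^*$ with $x_*\in\operatorname{supp}\rho$. Then $|P_j|\le e|P_j(x_*)|$ on the disc $D(x_*,r_0)$. Cauchy's estimates give $|P_j|\ge|P_j(x_*)|/2$, and hence $u_j\ge u_j^*-2$, on $D(x_*,r_0/10)$. By (T2),
$$\int e^{\beta(u_j-\zeta)}\,dx\ge N^{-C}e^{\beta u_j^*}.$$
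So the conditional density of $x_j$, given the other particles, is at most
$$N^Ce^{\beta(u_j(x)-u_j^*)}e^{-\beta\zeta(x)}.$$
This proves (a). It also shows that, outside an event of probability $N^Ce^{-(\log N)^2}$, every $j$ satisfies
$$|x_j|\le N^{C_0},\qquad u_j(x_j)\ge u_j^*-(\log N)^2/\beta .$$
We assume these inequalities from now on.

*Maximum principle.* We have $u^*\le u_j^*+\log(2N^{C_0})$. Put $K_j=e^{u^*+U(x_j)}$. Then, with $B=C(\log N)^2$,
$$|P'(x_j)|\ge e^{-B}K_j,\qquad |P|\le eK_j\ \text{ on }D(x_j,r_0).$$
Let $r=r_0^2e^{-B}/20$. On the circle $|z-x_j|=r$, Taylor's formula gives
$$|P(z)|\ge re^{-B}K_j-2eK_jr^2/r_0^2\ge\tfrac12re^{-B}K_j .$$
Thus $u\ge u^*-B'$ on all these circles, with $B'=C(\log N)^2$. Outside the discs they bound, $u$ is superharmonic, including at infinity. The same lower bound therefore holds there. Evaluating at infinity gives $u^*\le B'$. Hence $|u|\le B'$ on $\{\operatorname{Im}z>r\}$.

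*Counting function.* In the upper half-plane, the function $f(z)=\int h(t)(z-t)^{-1}dt$ has real part $u$. Its imaginary part is $-\pi h_y(x)$, where $h_y$ is the Poisson smoothing of $h$ at height $y$. We have $|f'(x+iy)|\le CB'/y$ for $y\ge2r$, and $|f|\le1$ for $y\ge N^C$. Integrating down to $y_0=r_0/n$ gives $|h_{y_0}|\le C(\log N)^3$.

On $[x,x+2r_0]$ we have $h\ge h(x)-1$, and everywhere $h\geq h(x)-n$. The Poisson kernel at $x+r_0+iy_0$ has mass at most $1/n$ outside this interval. So $h(x)\le h_{y_0}(x+r_0)+2$. In the same way $h(x)\ge h_{y_0}(x-r_0)-2$. This proves (b). ∎

## 4. Model gases

Fix a profile and let $F(x)=\int_{x_0}^x\rho$. Put
$$L=N^\epsilon,\qquad\ell=L^{1/2},\qquad\eta=L^{1-\gamma/2},$$
where $\epsilon>0$ is so small that $2L$ and $\int_{-2L}^{2L}|\rho|$ are at most $N^{\delta/4}$. Choose $a\in[-2L,-L]$ with $F(a)\in\mathbb Z$.

* In the two-sided case, choose $b\in[L,2L]$ with $F(b)\in\mathbb Z$. Put $J=(a,b)$ and $d(x)=\min(x-a,b-x)$.
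* In the one-sided case, put $b=\ell$, so that $F(b)=0$. Put $J=(a,0)$ and $d(x)=x-a$.

Let $I=[a,b]$ and $r(x)=\min(|x|,d(x))$. By (P2) and (P3),
$$\zeta=0\ \text{ and }\ r(x)\rho(x)\ge cL^{\gamma/2}\quad\text{on }\ \Omega=\{x\in J:|x|\ge\ell,\ d(x)\ge\eta\}.\tag{4.1}$$

Call $\psi\in C^\infty(\mathbb R)$ *regular* if:

* it vanishes off $I$ and where $d\le\eta$;
* it is constant on $[-\ell,\ell]$, with value zero in the one-sided case;
* $\psi^{(j)}(x)\prec r(x)^{-j}$ on $\Omega$ for $0\le j\le4$.

Call an absolutely continuous function $w$ on $I$ *small* if $w(0)=0$ and $\int_I|w'|\le N^{-c}$. For regular $\psi$ and small $w$, define the *model gas*
$$\mathbb G[\psi,w]=\mathbb P[\rho1_I+\psi',\ \zeta+w],$$
with infinite potential off $I$. By (4.1), $|\psi'|\le N^{-c}\rho$ on $\Omega$. The model gases are therefore tame, with a constant independent of $\psi$ and $w$.

Label the particles of a model gas $Y$ in increasing order by $F(a)+1,\dots,F(b)$, and let $n_Y(x)=F(a)+Y([a,x])$. With the probability stated in Lemma 2,
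$$|n_Y-F-\psi|\le\Lambda_0\quad\text{on }I.\tag{4.2}$$
Let $\Pi$ be the map that replaces each coordinate of a vector by the nearest point of $[-\ell,\ell]$.

**Lemma 3.** If $\psi_1,\psi_2$ are regular with $\psi_1(0)=\psi_2(0)$, and $w_1,w_2$ are small, then
$$\|\Pi_*\mathbb G[\psi_1,w_1]-\Pi_*\mathbb G[\psi_2,w_2]\|\le N^{-c}.$$

*Proof.* Let $M=Y-\rho1_I-\psi'$ and let $h$ be its distribution function. Adding $w$ multiplies the density by a constant times $\exp(\beta\int w'h)$. By (4.2) and (∗), we may assume $w_1=w_2=0$.

The difference $\psi_2-\psi_1$ is supported in $\Omega$. A dyadic partition of unity splits it into $O(\log N)$ smooth pieces $\varphi$. Each piece is supported in an interval $B\subset\Omega$ whose length $r$ is comparable to $r(x)$ on $B$, and satisfies $\varphi^{(j)}\prec r^{-j}$ for $j\le 4$. Adding the pieces one at a time, we may assume $\psi_2-\psi_1=\varphi$.

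Put $F_i=F+\psi_i$. Define $T=F_2^{-1}\circ F_1$ on $B$ and $T=\mathrm{id}$ elsewhere. This increasing diffeomorphism pushes the first background $\rho1_I+\psi_1'$ to the second. It satisfies $\zeta\circ T=\zeta$ and $\Pi\circ T=\Pi$.

Rescale $B$ to unit length and divide $F_1,F_2$ by $\int_B\rho$. Their derivatives up to order four are then bounded, and their first derivatives are bounded below. By (4.1), their difference is $O(N^{-c})$ in $C^4$. Therefore
$$|(T-\mathrm{id})^{(j)}|\le N^{-c}r^{1-j},\qquad 0\le j\le3.$$
For $k(x,y)=\log\frac{T(x)-T(y)}{x-y}$, this gives
$$\iint|\partial_x\partial_yk|+\int|(\log T')'|\le N^{-c}.\tag{4.3}$$
Indeed, both integrals are invariant under affine rescaling, so take $B=[0,1]$. Then $k$ vanishes unless one variable is in $B$, and $|\partial_x\partial_yk|\le CN^{-c}/(1+y^2)$ for $x\in B$.

The density of a model gas with $w=0$ is proportional to
$$\exp\Big(\frac\beta2\iint_{x\ne y}\log|x-y|\,dM\,dM-\beta\int\zeta\,dY\Big).$$
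Change variables by $T$, using $k(x,x)=\log T'(x)$. The pullback of the second gas has density $\text{const}\cdot e^\Theta$ with respect to the first, where
$$\Theta=\frac\beta2\iint k\,dM\,dM+\Big(1-\frac\beta2\Big)\int\log T'\,dM .$$
Integration by parts and (4.3) give $|\Theta|\le CN^{-c}\Lambda_0^2$ when $\|h\|_\infty\le\Lambda_0$. The transport replaces $h$ by $h\circ T^{-1}$, so this event is likely under both laws by (4.2). Now apply (∗). ∎

We will also use the operator
$$\mathcal Df(x)=\mathrm{p.v.}\int\frac{f(x)-f(t)}{(x-t)^2}\,dt .$$
At points near which $f$ is $C^2$, it equals $-\pi\partial_y$ of the Poisson extension of $f$. At such points it also equals $(U^{df})'$, provided $df$ is a finite measure with compact support. If $f\in C^2(\mathbb R)$ is supported in an interval of length $r$, scaling gives
$$\|\mathcal Df\|_{L^1(\mathbb R)}\le Cr^2\|f''\|_\infty.\tag{4.4}$$

In the two-sided case, let $\omega(x)=\omega_0(\log|x|/\log L)$. Here $\omega_0$ is a fixed smooth function equal to 1 on $(-\infty,\frac12]$ and to 0 on $[\frac34,\infty)$. For $|t|\le H$ the function $t\omega$ is regular, and we put $\mathbb G_t=\mathbb G[t\omega,0]$. In both cases $\mathbb G_0=\mathbb G[0,0]$.

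## 5. Monotonicity

For probability densities on $\mathbb R^n$, write $f\preceq g$ if
$$f(x)g(y)\le f(x\wedge y)\,g(x\vee y)\quad\text{for all }x,y,$$
where $\wedge$ and $\vee$ act coordinatewise. The condition is bilinear in $(f,g)$. So if it holds between all members of two families, it holds between their mixtures.

**Lemma 4.** For $i=1,2$, let $f_i$ be a probability density proportional to
$$\prod_{j<k}(x_k-x_j)_+^\beta\prod_jW(x_j)\,e^{\beta v_i(x_j)}1_{(a_i,b_i)}(x_j),$$
where $W\ge0$ and $a_1\le a_2<b_1\le b_2$. If $v_2-v_1$ is nondecreasing on $(a_2,b_1)$, then $f_1\preceq f_2$.

*Proof.* We check the inequality factor by factor. For a pair factor, the only nontrivial case is that of nested intervals, say $x_j\le y_j<y_k\le x_k$. Then
$$(y_k-x_j)(x_k-y_j)-(x_k-x_j)(y_k-y_j)=(x_k-y_k)(y_j-x_j)\ge0.$$
For a one-body factor, the only nontrivial case is $a_2<y_j<x_j<b_1$. There the inequality is the monotonicity of $v_2-v_1$. ∎

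**Lemma 5.** If $f_1\preceq f_2\preceq f_3$, then $\|\Pi_*f_2-\Pi_*f_1\|\le\|\Pi_*f_3-\Pi_*f_1\|$.

*Proof.* We use the four functions theorem [KR, Theorem 2.1]: if nonnegative functions on $\mathbb R^n$ satisfy $g_1(x)g_2(y)\le g_3(x\wedge y)g_4(x\vee y)$ for all $x,y$, then $\int g_1\int g_2\le\int g_3\int g_4$.

By refining finite partitions of $[-\ell,\ell]$, it suffices to prove the claim when $\Pi$ is replaced by a nondecreasing step function with finitely many values, applied to each coordinate. Let $p_i$ be the resulting discrete laws. The theorem, applied to the restrictions of $f_1,f_2$ to fibres, gives
$$p_1(u)p_2(v)\le p_1(v)p_2(u)\quad\text{for }u\ge v .$$
Hence $p_2(v)>p_1(v)$ implies $p_2(u)\ge p_1(u)$ for all $u\ge v$. Let $A$ be the increasing set generated by $\{p_2>p_1\}$. Then $\|p_2-p_1\|=p_2(A)-p_1(A)$.

A second application of the theorem gives $p_2(A)p_3(A^c)\le p_2(A^c)p_3(A)$, that is, $p_2(A)\le p_3(A)$. So $\|p_2-p_1\|\le p_3(A)-p_1(A)\le\|p_3-p_1\|$. ∎

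## 6. The exterior acts only through a phase

Let $X$ be distributed as an admissible gas $\mathbb P=\mathbb P[\rho_N,\zeta_N]$. Call its configuration outside $I$ *good* if the event in Lemma 2(b) has conditional probability at least $1-1/N$. In the one-sided case we also require that there is no particle in $(\ell,L]$.

By Lemma 2, (P3) and Markov's inequality, the exterior is good with probability at least $1-1/N$. In the one-sided case, (T2) and (P3) also force $\rho_N=0$ on $[\ell,L]$.

**Proposition 6.** Let $\mathbb Q$ be the conditional law of the particles in $I$, given a good exterior.

* In the one-sided case, $\mathrm{TV}_\ell(\mathbb Q,\mathbb G_0)\le N^{-c}$.
* In the two-sided case there is $\vartheta\in\mathbb R$, depending on the exterior, such that $\mathrm{TV}_\ell(\mathbb Q,\mathbb G_t)\le N^{-c}$ for **every** $t\in\vartheta+\mathbb Z$ with $|t|\le H$.

*Proof.* **Step 1: boundary data.** Put $M_{\rm out}=(X-\rho_N)1_{I^c}$. The one-body potential of $\mathbb Q$ is $U^{\rho_N1_I}+\zeta_N-U^{M_{\rm out}}$. Replace it by
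$$U^{\rho1_I}+\zeta-U^{M_{\rm out}}.$$
The potential changes by at most $CLN^{-\delta}$ on $I$, and $I$ contains at most $2N^{\delta/4}$ particles. The density therefore changes by a factor $1+O(N^{-\delta/2})$. We keep the name $\mathbb Q$ for the new law.

Fix an integer $m$ with $|m|\le2H$, taking $m=0$ in the one-sided case. Label the particles in $I$ in increasing order so that the last has label $F(b)+m$. Their counting function is $n_X(x)=F(b)+m-X((x,b])$. Define $g$ on $\mathbb R\setminus J$ by
$$g(t)=\begin{cases}n_X(a)-F(a)-M_{\rm out}((t,a)),&t\le a,\\ m+M_{\rm out}((b,t]),&t\ge b,\end{cases}$$
and by $g=0$ on $[0,b]$ in the one-sided case.

The exterior determines the number of particles in $I$, so $g$ depends only on the exterior and on $m$. Goodness gives
$$|g|\le|m|+2\Lambda_0+1\le\Lambda .$$
In the one-sided case, $g=0$ on all of $[0,L]$. With $\mathbb Q$-probability at least $1-2/N$,
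$$|n_X-F|\le\Lambda\quad\text{on }I.\tag{6.1}$$

**Step 2: barriers.** Let $\hat g$ be the bounded harmonic function on $\mathbb C\setminus(\mathbb R\setminus J)$ with boundary values $g$ from both sides. Set $\hat g=g$ on $\mathbb R\setminus J$. This function is symmetric under conjugation, so $\mathcal D\hat g=0$ on $J$.

Write $J=(a,b')$. Let $\mathfrak b=0$ off $J$, and on $J$ let
$$\mathfrak b(x)=\sqrt{\frac\eta L}\sqrt{\frac{b'-x}{x-a}} .$$
In the two-sided case, add the mirror image $\sqrt{\eta/L}\sqrt{(x-a)/(b'-x)}$. The Poisson extension of $\mathfrak b$ is the real part of the same expression at complex $x$. Hence $\mathcal D\mathfrak b=0$ on $J$. On $J$ we have $\mathfrak b\ge1/3$ where $d\le4\eta$, and $\mathfrak b\le C$ where $d\ge\eta$.

Put $\Phi^\pm=\hat g\pm9\Lambda\mathfrak b$. Then
$$\mathcal D\Phi^\pm=0\ \text{ on }J,\qquad\Phi^\pm=g\ \text{ off }J,\qquad\pm\Phi^\pm\ge2\Lambda\ \text{ on }J\cap\{d\le4\eta\}.\tag{6.2}$$

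Write $\Phi$ for either function. Interior estimates for $\hat g$ and the formula for $\mathfrak b$ give $\Phi^{(j)}\prec r(x)^{-j}$ on $\Omega$. Near the origin we have better bounds.

In the two-sided case, let $\theta=\hat g(0)$. For $|x|\le2\ell$,
$$\Phi-\theta\prec\ell/L+\sqrt{\eta/L},\qquad\Phi^{(j)}\prec L^{-j}\quad(j\ge1).\tag{6.3}$$

In the one-sided case, let $\theta=0$. Extend $\Phi$ harmonically to the slit plane as above. The function $v\mapsto\Phi(-Lv^2)$ is harmonic on the right half of the unit disc and vanishes on the vertical diameter. By odd reflection it is harmonic on the disc, and its derivatives are $\prec1$ on $|v|\le1/2$. Consequently
$$\Phi^{(j)}(x)\prec|x/L|^{1/2}|x|^{-j}\ \text{ on }[-2\ell,0),\qquad\mathcal D\Phi(x)\prec(Lx)^{-1/2}\ \text{ on }(0,\ell].\tag{6.4}$$

**Step 3: two model gases.** Choose smooth cutoffs $\chi$ and $\chi_0$ with the natural derivative bounds, as follows. The function $\chi$ vanishes off $I$ and where $d\le\eta$, and equals 1 on $I\cap\{d\ge2\eta\}$. (In the one-sided case it need only be smooth on $I$, since $\Phi=0$ near $b$.) The function $\chi_0$ equals 1 on $[-\ell,\ell]$ and vanishes off $[-2\ell,2\ell]$. Define
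$$e=\chi_0(\Phi-\theta),\qquad\psi=\chi\Phi-e,\qquad w(x)=\int_0^x(\mathcal De-\mathcal D\Phi).$$
Then $\psi$ is regular and $\psi(0)=\theta$.

The function $w$ is small. In the two-sided case, $\mathcal D\Phi=0$ on $J$, and (4.4) and (6.3) give $\|\mathcal De\|_{L^1}\prec\ell/L+\sqrt{\eta/L}$. In the one-sided case, split $e$ dyadically at 0. By (4.4) and (6.4), the piece at scale $r$ contributes $\prec\sqrt{r/L}$. Summing, and using (6.4) for $\mathcal D\Phi$, we get $\int_I|w'|\prec\sqrt{\ell/L}$.

Let $\mathbb G^\pm=\mathbb G[\psi^\pm,w^\pm]$. By construction, $(U^{\psi'}+w)'=-\mathcal D((1-\chi)\Phi)$. So for almost every $x\in I$ with $d(x)>2\eta$,
$$(U^{\psi'}+w)'(x)=\int_{I^c}\frac{g(t)\,dt}{(x-t)^2}+\int_I\frac{(1-\chi(t))\Phi(t)}{(x-t)^2}\,dt.\tag{6.5}$$

**Step 4: ordering.** Let $p=\lfloor F(a+3\eta)\rfloor$. Let $q=\lfloor F(b-3\eta)\rfloor$ in the two-sided case and $q=0$ in the one-sided case. In each of the gases $\mathbb Q,\mathbb G^+,\mathbb G^-$, call the particles with labels $p+1,\dots,q$ *free* and the others *frozen*. The free particles lie between two *walls*, the particles with labels $p$ and $q+1$. In the one-sided case, the right wall is the point $b$.

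Call a configuration *rigid* if it satisfies (6.1) or (4.2), as appropriate. Call a frozen configuration *acceptable* if rigidity has positive conditional probability given it. Let $f,f^+,f^-$ be the densities of the free particles under $\mathbb Q,\mathbb G^+,\mathbb G^-$, conditioned on acceptability. This conditioning changes each law by $O(1/N)$. We claim that
$$f^+\preceq f\preceq f^-.\tag{6.6}$$

Take acceptable frozen configurations for $\mathbb Q$ and $\mathbb G^+$. Complete them to rigid configurations $X=(x_i)$ and $Y=(y_i)$. By (4.1), the mass of an interval of length $\eta$ in the layer $\{\eta\le d\le4\eta\}$ exceeds every fixed power of $\log N$. So all walls that are particles lie in $\{2\eta<d<4\eta\}$.

On $J\cap\{d\le4\eta\}$ we have $\psi^+=\chi\Phi^+$. There (4.2), (6.1) and (6.2) give
$$n_Y-n_X+(1-\chi)\Phi^+\ge\Phi^+-2\Lambda\ge0.\tag{6.7}$$
In particular $n_Y\ge n_X$ on $\{2\eta\le d\le4\eta\}$. It follows that $y_p\le x_p$ and $y_{q+1}\le x_{q+1}$.

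Let $\Gamma(n)=\min(n,p)+\max(n,q)$, a nondecreasing function. The jumps of $\Gamma(n_X)$ are exactly the frozen particles of $X$, and likewise for $Y$. The difference $\Delta=\Gamma(n_Y)-\Gamma(n_X)$ has three properties:

* it equals $n_Y-n_X$ where $d\le2\eta$;
* it is nonnegative where $2\eta\le d\le4\eta$;
* it vanishes on $(x_p,y_{q+1})$.

Together with (6.7), they show that
$$\Delta+(1-\chi)\Phi^+\ge0\quad\text{a.e. on }I.\tag{6.8}$$

Given the frozen particles, the two laws of the free particles have the form in Lemma 4. The common weight is $W=e^{-\beta(U^{\rho1_I}+\zeta)}$, and
$$v_X=U^{X_{\rm frozen}+M_{\rm out}},\qquad v_Y=U^{Y_{\rm frozen}}-U^{(\psi^+)'}-w^+ .$$
The function $g1_{I^c}-\Delta1_I$ has no jump at $a$ or $b$, by the definition of $g$. Its distributional derivative is $M_{\rm out}+X_{\rm frozen}-Y_{\rm frozen}$, and it vanishes on $(x_p,y_{q+1})$. Apply $\mathcal D$ to it and add (6.5). The terms containing $g$ cancel, and for almost every $x\in(x_p,y_{q+1})$ we obtain
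$$(v_X-v_Y)'(x)=\int_I\frac{\Delta(t)+(1-\chi(t))\Phi^+(t)}{(x-t)^2}\,dt\ \ge\ 0,$$
by (6.8).

Lemma 4 now orders the two conditional densities. Averaging over both frozen configurations gives $f^+\preceq f$. For $\mathbb G^-$, the inequalities (6.7), (6.8) and those between the walls are all reversed, which gives $f\preceq f^-$. This proves (6.6).

**Step 5: conclusion.** Since $\psi^+(0)=\psi^-(0)=\theta$, Lemma 3 gives $\|\Pi_*f^--\Pi_*f^+\|\le N^{-c}$. Lemma 5 and (6.6) then give $\|\Pi_*f-\Pi_*f^+\|\le N^{-c}$. Acceptable frozen configurations have no particle in $(-\ell,\ell)$. Therefore
$$\mathrm{TV}_\ell(\mathbb Q,\mathbb G^+)\le N^{-c}.$$

In the one-sided case, Lemma 3 lets us replace $\mathbb G^+$ by $\mathbb G_0$.

In the two-sided case, changing $m$ adds the same constant to $g$ and to $\hat g$. So $\theta=\vartheta+m$, where $\vartheta$ depends only on the exterior and $|\vartheta|\le2\Lambda_0+1$. Every $t\in\vartheta+\mathbb Z$ with $|t|\le H$ equals $\theta$ for some $|m|\le2H$. For this $m$, Lemma 3 lets us replace $\mathbb G^+$ by $\mathbb G_t$. ∎

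## 7. Removing the phase

**Lemma 7.** In the two-sided case, for each $\vartheta\in\mathbb R$ there is a convex combination $\mathbb M_\vartheta$ of the laws $\{\mathbb G_t:t\in\vartheta+\mathbb Z,\ |t|\le H\}$ such that $\|\mathbb M_\vartheta-\mathbb M_0\|\le N^{-c}$.

*Proof.* We have $d\mathbb G_t/d\mathbb G_0\propto e^{tZ}$, where $Z=-\beta\int U^{\omega'}d(Y-\rho1_I)$. Integration by parts gives
$$Z=\sigma^2t+\beta\int_I(n_Y-F-t\omega)\,\mathcal D\omega,\qquad\sigma^2=\beta\int\omega\,\mathcal D\omega .$$
A dyadic decomposition and (4.4) give $\|\mathcal D\omega\|_{L^1}\le C\log N$.

The number $\sigma^2/(\pi\beta)$ is the Dirichlet energy of the harmonic extension of $\omega$ to the upper half-plane. Comparing with the radial extension $\omega(|z|)$, we get
$$0\le\sigma^2\le\pi^2\beta\int_0^\infty\omega'(r)^2\,r\,dr\le\frac{C_1}{\log N}.$$

Put $\tau=2C_1/\log N$, and define the probability measure $\mathbb M_\vartheta$ by
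$$\frac{d\mathbb M_\vartheta}{d\mathbb G_0}\ \propto\sum_{\substack{t\in\vartheta+\mathbb Z\\|t|\le H}}e^{tZ-\tau t^2/2}=e^{Z^2/(2\tau)}\sum_{\substack{t\in\vartheta+\mathbb Z\\|t|\le H}}e^{-\tau(t-Z/\tau)^2/2}.$$
The first expression shows that it is a convex combination of the required laws.

By (4.2), under each of these laws, with probability at least $1-1/N$,
$$|Z|\le\tfrac12\tau H+C(\log N)^5\le\tfrac34\tau H .$$
Hence $|Z|\le\frac34\tau H$ with probability at least $1-1/N$ under every $\mathbb M_\vartheta$. On this event, removing the restriction $|t|\le H$ changes the last sum by less than $1/N$. By Poisson summation, the unrestricted sum equals
$$\sqrt{2\pi/\tau}\,\big(1+O(e^{-2\pi^2/\tau})\big)=\sqrt{2\pi/\tau}\,\big(1+O(N^{-c})\big),$$
uniformly in $\vartheta$ and $Z$. Now apply (∗). ∎

**Proof of Theorem 1.** Let $\overline{\mathbb G}$ be $\mathbb G_0$ in the one-sided case and $\mathbb M_0$ in the two-sided case. Proposition 6, Lemma 7 and convexity of total variation give $\mathrm{TV}_\ell(\mathbb Q,\overline{\mathbb G})\le N^{-c}$ for every good exterior. The law $\overline{\mathbb G}$ depends neither on the exterior nor on the admissible gas. Averaging over the exterior, we find that any two $(N,C_0,\delta)$-admissible gases satisfy
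$$\mathrm{TV}_{N^c}(\mathbb P,\mathbb P')\le N^{-c}.\tag{7.1}$$

Choose $a_N\in[-2N,-N]$ such that $\rho$ has integer mass on $[a_N,N]$. Let $\mathbb T_N$ be the gas with background $\rho1_{[a_N,N]}$ and potential $\zeta$, confined to $[a_N,N]$. There is a fixed $C_0$ such that $\mathbb T_{N'}$ is $(N,C_0,1)$-admissible whenever $N\le N'\le2N$. Summing (7.1) over dyadic scales gives
$$\mathrm{TV}_{N^c}(\mathbb T_N,\mathbb T_{N'})\le CN^{-c}\quad\text{for all }N'\ge N .$$
So the restrictions of $\mathbb T_N$ to each bounded interval converge in total variation. The limits are consistent and define a simple point process $\Xi$, with $\mathrm{TV}_{N^c}(\mathbb T_N,\Xi)\le CN^{-c}$. Comparing an arbitrary admissible gas with $\mathbb T_N$ by (7.1), and decreasing $c$, gives the stated bound.

Now fix $R$ and $j$. By Lemma 2, the number of particles in $(-R,R)$ is at most $3\Lambda_0$ outside an event of probability $e^{-(\log N)^2/2}$. It is always at most $N^{C_0}$. By (7.1), the $j$-point functions of two admissible gases therefore differ by $O(\Lambda_0^jN^{-c})$ in $L^1((-R,R)^j)$.

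The same dyadic sum shows that these functions converge in $L^1$. In particular, all moments of the number of particles stay bounded. Uniform integrability then identifies the limits as the correlation functions of $\Xi$. ∎

Taking $N$ to be a large power of $R$ in Theorem 1 and Lemma 2, we also get
$$\mathbb P\Big(\big|\Xi(B)-\textstyle\int_B\rho\big|\le C(\log R)^4\ \text{ for all intervals }B\subset(-R,R)\Big)\to1\tag{7.2}$$
as $R\to\infty$. Thus $\Xi$ has infinitely many points, and the different profiles in the next section give different processes.

## 8. Proofs of Theorems A–D

**Theorems A and C.** The law of $X_N$ is $\mathbb P[\rho_N,\zeta_N]$, where
$$\rho_N(x)=\frac N{A_N}\varrho_V(E+x/A_N),\qquad\zeta_N(x)=N\zeta_V(E+x/A_N).$$
This gas is tame. Condition (T1) holds because $\varrho_V$ is bounded. Condition (T2) holds because $\zeta_V$ is nonnegative, locally Hölder and zero on $S$. Condition (T3) holds because $\zeta_V(x)\ge\log|x|$ for large $|x|$.

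At an interior point, take the profile $\rho=|x|^\kappa$, $\zeta=0$. At an edge, (1.1) and $\zeta_V\ge0$ give $\zeta_V'(E+x)=\pi c_Ex^\kappa(1+O(x))$ for $x>0$. There we take
$$\rho=|x|^\kappa1_{x<0},\qquad\zeta=\frac{\pi x^{\kappa+1}}{\kappa+1}1_{x>0}.$$
In both cases, on $[-N^\delta,N^\delta]$ with $\delta$ small,
$$|\rho_N-\rho|+|\zeta_N-\zeta|\le C(1+|x|)^{\kappa+2}/A_N .$$
In Theorem C the profile is $(1,0)$ and the error is $O((|x|/N)^\alpha)$. So the gases are admissible for small $\delta$, and Theorem 1 applies. ∎

**Theorem B.** Let $\varpi$ be the density of the equilibrium measure of the set $S$ without external field. Let $G=U^\varpi-\log\operatorname{cap}S$ be its Green function. We use the classical description of these objects for a finite union of intervals. The density $\varpi$ is positive and analytic in the interior of $S$, and $G=0$ on $S$. At distance $t$ from an endpoint,
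$$\varpi=c't^{-1/2}(1+O(t))\ \text{ inside }S,\qquad G=2\pi c't^{1/2}(1+O(t))\ \text{ outside }S,$$
with $c'>0$ depending on the endpoint.

Put $m=b_VsN^\alpha$. Up to an additive constant,
$$\tfrac12(N-m)V=U^{(N-m)\varrho_V+m\varpi}+\big[(N-m)\zeta_V-mG\big].$$
This writes the ensemble as a gas with a signed background of mass $N$. The bracket vanishes on $S$. For tameness, it remains to bound the negative mass of the background and the negative part of the bracket.

Near an edge of exponent $\kappa'$, both are $O\big(|m|(|m|/N)^{1/(2\kappa'+1)}\big)$. Near a singular interior point, the negative mass is $O\big(|m|(|m|/N)^{1/\kappa}\big)$. These quantities are bounded at $E$ by the choice of $\alpha$, and at the regular edges because $\alpha\le1/3$. Elsewhere the background and the bracket are nonnegative.

If $E$ is interior, take $b_V=c_E^\alpha/\varpi(E)$. After rescaling, the gas is admissible for the profile
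$$\rho=|x|^\kappa+s,\qquad \zeta=0.$$
If $E$ is an edge, take $b_V=c_E^\alpha/c'$. The profile is then
$$\rho=\big(|x|^\kappa+s|x|^{-1/2}\big)1_{x<0},\qquad\zeta=\Big(\frac{\pi x^{\kappa+1}}{\kappa+1}-2\pi s\sqrt x\Big)1_{x>0}.$$
In both cases, each term has relative error $O(|m|/N+|x|/A_N)$. The profiles do not depend on $V$, so Theorem 1 finishes the proof. ∎

**Theorem D.** The hypotheses give $\zeta_N(x)\ge cx^{\kappa+1}$ on $[0,A_N]$, and $\zeta_N(x)\ge cN(1+\log(x/A_N))$ for $x\geq A_N$. By Lemma 2(a),
$$\mathbb P(\max X_N>t)\le N^{C_2}e^{-c_2t^{\kappa+1}},\qquad1\le t\le A_N.\tag{8.1}$$

For large $t$, apply (8.1) and (1.2) with $N=\lfloor\exp(c_2t^{\kappa+1}/(2C_2))\rfloor$. They show that $\Xi_{\beta,\kappa}$ has a point in $(t,2t]$ with probability at most $e^{-ct^{\kappa+1}}$. Summing over dyadic intervals gives the tail bound. By (7.2) the process is nonempty, so $\xi$ is a finite random variable.

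By (8.1), with probability tending to one $X_N$ has no point to the right of the window in (1.2). Hence $\max X_N$ converges in law to $\xi$.

Finally, fix $f\in C_c^\infty(0,\infty)$ with $\|f\|_2=1$. The quadratic form $\langle f,\mathcal S_{\beta,k}f\rangle$ is a nondegenerate Gaussian variable, and it bounds the bottom of the spectrum from above. Therefore
$$\mathbb P(-\inf\operatorname{spec}\mathcal S_{\beta,k}>t)\ge e^{-Ct^2}\quad\text{for large }t .$$
For $k\ge1$ we have $\kappa+1\ge7/2$. This is incompatible with the tail of any positive multiple of $\xi$. The polynomial potentials with $\varrho_V\propto(1-x)^{2k}\sqrt{1-x^2}$ satisfy the hypotheses of the theorem, and so give explicit counterexamples to the conjecture. ∎

## References

[A] Y. Ameur, A localization theorem for the planar Coulomb gas in an external field, *Electron. J. Probab.* 26 (2021).

[AR] Y. Ameur, J. L. Romero, The planar low temperature Coulomb gas: separation and equidistribution, arXiv:2010.10179.

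[As] T. Assiotis, Uniqueness for DLR equations of Sine$_\beta$, arXiv:2609.06832.

[Be] F. Bekerman, Transport maps for β-matrix models in the multi-cut regime, *Random Matrices Theory Appl.* 7 (2018).

[BFG] F. Bekerman, A. Figalli, A. Guionnet, Transport maps for β-matrix models and universality, *Comm. Math. Phys.* 338 (2015).

[BLS] F. Bekerman, T. Leblé, S. Serfaty, CLT for fluctuations of β-ensembles with general potential, *Electron. J. Probab.* 23 (2018).

[Bl] H.-P. Blatt, On the distribution of simple zeros of polynomials, *J. Approx. Theory* 69 (1992).

[BI] P. Bleher, A. Its, Double scaling limit in the random matrix model: the Riemann–Hilbert approach, *Comm. Pure Appl. Math.* 56 (2003).

[BEY1] P. Bourgade, L. Erdős, H.-T. Yau, Universality of general β-ensembles, *Duke Math. J.* 163 (2014).

[BEY2] P. Bourgade, L. Erdős, H.-T. Yau, Edge universality of beta ensembles, *Comm. Math. Phys.* 332 (2014).

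[BH] P. Bourgade, J. Huang, Loop equations characterize random matrix statistics, arXiv:2607.07617.

[CL] S. Chabredier, T. Leblé, DLR variational principle for the one-dimensional log-gas and another proof of existence of Sine-beta, arXiv:2611.19271.

[CIK] T. Claeys, A. Its, I. Krasovsky, Higher-order analogues of the Tracy–Widom distribution and the Painlevé II hierarchy, *Comm. Pure Appl. Math.* 63 (2010).

[CK] T. Claeys, A. Kuijlaars, Universality of the double scaling limit in random matrix models, *Comm. Pure Appl. Math.* 59 (2006).

[CV] T. Claeys, M. Vanlessen, Universality of a double scaling limit near singular edge points in random matrix models, *Comm. Math. Phys.* 273 (2007).

[DG] P. Deift, D. Gioev, *Random Matrix Theory: Invariant Ensembles and Universality*, AMS, 2009.

[DKM] P. Deift, T. Kriecherbauer, K. McLaughlin, New results on the equilibrium measure for logarithmic potentials in the presence of an external field, *J. Approx. Theory* 95 (1998).

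[DKMVZ] P. Deift, T. Kriecherbauer, K. McLaughlin, S. Venakides, X. Zhou, Uniform asymptotics for polynomials orthogonal with respect to varying exponential weights and applications to universality questions in random matrix theory, *Comm. Pure Appl. Math.* 52 (1999).

[FP] J. Fröhlich, C.-E. Pfister, On the absence of spontaneous symmetry breaking and of crystalline ordering in two-dimensional systems, *Comm. Math. Phys.* 81 (1981).

[KR] S. Karlin, Y. Rinott, Classes of orderings of measures and related correlation inequalities I, *J. Multivariate Anal.* 10 (1980).

[KRV] M. Krishnapur, B. Rider, B. Virág, Universality of the stochastic Airy operator, *Comm. Pure Appl. Math.* 69 (2016); arXiv:1306.4832.

[KM] A. Kuijlaars, K. McLaughlin, Generic behavior of the density of states in random matrix theory and equilibrium problems in the presence of real analytic external fields, *Comm. Pure Appl. Math.* 53 (2000).

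[L] A. Little, A Riemann–Hilbert approach to skew-orthogonal polynomials of symplectic type, *SIGMA* 20 (2024), 076; arXiv:2306.14107.

[RRV] J. Ramírez, B. Rider, B. Virág, Beta ensembles, stochastic Airy spectrum, and a diffusion, *J. Amer. Math. Soc.* 24 (2011).

[S1] M. Shcherbina, Orthogonal and symplectic matrix models: universality and other properties, *Comm. Math. Phys.* 307 (2011).

[S2] M. Shcherbina, Change of variables as a method to study general β-models: bulk universality, *J. Math. Phys.* 55 (2014).

[VV] B. Valkó, B. Virág, Continuum limits of random matrices and the Brownian carousel, *Invent. Math.* 177 (2009).
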